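\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm, fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\pr}[1]{\langle #1 \rangle}

\begin{document}

\title{Demazure characters and Littlewood--Richardson coefficients have large rank limits; Patching tableaux without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $\lambda$ be a partition with $n$ parts of size $O(n)$ and let $\pi$ be a permutation of $\{1, \ldots, n\}$. The Demazure character (key polynomial) indexed by $(\lambda,\pi)$ is a sum over a set of tableaux. Proctor and Willis showed that this set is convex only in the 312-avoiding case, where the character is a flagged Schur function. We let $n$ grow while the rescaled shape and the rescaled graph of $\pi$ converge, and we make no assumption on patterns. We show that $n^{-2}$ times the logarithm of the Demazure character converges, and that the content of a random Demazure tableau satisfies a large deviation principle. We prove the corresponding theorem for the Littlewood--Richardson coefficients and for their refinements by $\pi$. Hence a random irreducible component of a tensor product of two $GL_n$-modules satisfies a large deviation principle at speed $n^2$. Belinschi, Guionnet, and Huang had obtained an upper bound, with a matching lower bound at special profiles. We deduce a large deviation principle for the spectrum of $H + UH'U^*$, where $U$ is Haar unitary and $H, H'$ have arbitrary bounded limiting spectra. Narayanan and Sheffield had proved this under regularity assumptions on the spectra.
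\end{abstract}

\noindent\textbf{Keywords.} Demazure character, Key polynomial, Littlewood--Richardson coefficient, Horn's problem, Large deviations, Permuton

\vspace{.5pc}\noindent\textbf{MSC Codes.} 05E10, 05A16, 17B10, 60F10, 60B20

\begin{center}
\begin{tabular}{cl}
\underline{\S\S} & \underline{Content} \\
2 & Definitions \\
3; 4 & Chains; Perturbing the shapes and the permutation \\
5; 6; 7 & Building large tableaux from pieces of small ones \\
8 & Existence of the limits \\
9 & Tensor products and Hermitian matrices \\
10 & Earlier work; Problems
\end{tabular}
\end{center}

\section{Introduction}

Our arguments are mostly tableau combinatorics. The representation theory that we need is collected in Fact \ref{facts} and Section 4. Readers who have come for Littlewood--Richardson coefficients or for random matrices may take $\pi$ to be the longest permutation and ignore everything said about chains. Two open problems appear in Section 10.

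Fix a partition $\lambda$ with at most $n$ parts and a permutation $\pi \in S_n$. The Demazure polynomial $d_\lambda(\pi;x)$ is the generating function for a set $\D_\lambda(\pi)$ of semistandard tableaux of shape $\lambda$. Reiner and Shimozono \cite{RS} and Postnikov and Stanley \cite{PS} studied when it is a flagged Schur function, and thus a determinant. Proctor and Willis \cite{PW} proved that this happens exactly when $\D_\lambda(\pi)$ is convex, and exactly when $\pi$ avoids 312 in a sense relative to $\lambda$. So for a given $\lambda$, at most $4^n$ of the Demazure polynomials are of this kind. For these, $\D_\lambda(\pi)$ is a set of families of non-intersecting paths, and it can be counted for large $n$ with the methods developed for tilings. How large are the other Demazure sets?

The same question can be asked for a finer count. Let $\mu$ and $\nu$ be partitions. The refined Littlewood--Richardson coefficient $c_{\lambda\mu}^\nu(\pi)$ counts the tableaux in $\D_\lambda(\pi)$ that satisfy the Littlewood--Richardson condition for $\mu$ and $\nu$. When $\pi$ is the longest permutation it is the usual coefficient $c_{\lambda\mu}^\nu$. When all parts have size $O(n)$, these counts are at most $\exp(O(n^2))$. The first thing one wants to know is whether the constant in the exponent is determined by the limit shapes.

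Our two main results say that it is. Suppose that the shapes of $\lambda$ and $\mu$ and the rank function of $\pi$ converge after rescaling by $n$. Theorem \ref{thmD} implies that
\[
\lim_{n \to \infty} \; n^{-2} \log d_\lambda\bigl(\pi; e^{y(1/n)}, e^{y(2/n)}, \ldots, e^{y(1)}\bigr)
\]
exists for every continuous function $y$. Taking $y = 0$ gives the growth rate for the dimension of the Demazure module. Theorem \ref{thmC} says that the sum of the $c_{\lambda\mu}^\nu(\pi)$ over the $\nu$ near a given limit shape also has a well defined growth rate. No smoothness or strictness is required of the limits. Two large deviation principles follow in Section 9. The first concerns a random component of $V(\lambda) \otimes V(\mu)$. The second concerns the spectrum of a sum of two independently rotated Hermitian matrices, which is the randomized form of Horn's problem. All of these are existence theorems: we do not obtain closed formulas for the rates.

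The proofs turn many tableaux of one large rank $n$ into many tableaux of every much larger rank $N$. We record a tableau as the matrix that counts the occurrences of each value in each row. Three conditions must be tracked: being semistandard, being a Demazure tableau, and the Littlewood--Richardson condition. Each of them is certified by monotone functions on the cells of this matrix, which we call potentials. For the Demazure condition this comes from Section 3, and it is our substitute for convexity. Monotone functions are nearly affine on most small blocks (Section 5). We magnify the matrix and pave each such block with independently chosen copies of its possible fillings. Inserting a few thin strips makes the result semistandard (Section 6). The other two conditions then hold approximately (Section 7). They are restored at a negligible cost with the results of Section 4, which use small tensor factors and raising operators. Section 10 credits the sources for these ideas.

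\section{General definitions}

Set $[n] := \{1, \ldots, n\}$ and $x_+ := \max\{x,0\}$. A \emph{partition of rank $n$} is a weakly decreasing $n$-tuple of non-negative integers. Fix two of them, $\lambda$ and $\mu$. Let $\T_\lambda$ be the set of semistandard tableaux of shape $\lambda$ with values from $[n]$. Let $\Theta(T)$ be the content of $T$. For $\pi \in S_n$, the key $Y_\lambda(\pi)$ is the tableau whose columns of length $p$ hold $\pi_1, \ldots, \pi_p$. When $\pi$ is the identity we write $Y_\lambda$. As in \cite{PW}, the set $\D_\lambda(\pi)$ consists of the $T \in \T_\lambda$ whose right key is at most $Y_\lambda(\pi)$, and $d_\lambda(\pi;x) := \sum_{T \in \D_\lambda(\pi)} x^{\Theta(T)}$. The \emph{rank function} of $\pi$ is $r_\pi(p,q) := |\{ i \leq p : \pi_i > q \}|$ for $0 \leq p, q \leq n$.

Let $T \in \T_\lambda$. Its \emph{census matrix} $m$ has at the \emph{cell} $(i,j)$ the number $m_{ij}$ of values $j$ in row $i$. This matrix is upper triangular and it determines $T$. Set
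\[
X(i,j) := m_{i1} + \cdots + m_{ij}, \qquad W(i,j) := \mu_j + m_{1j} + \cdots + m_{ij}.
\]
Column strictness is expressed by $X(i+1,j+1) \leq X(i,j)$. We say that $T$ is \emph{$\mu$-dominant} if $W(i,j+1) \leq W(i-1,j)$ for all $i \in [n]$ and $j \in [n-1]$. Define $c_{\lambda\mu}^\nu(\pi)$ to be the number of $\mu$-dominant $T \in \D_\lambda(\pi)$ with $\mu + \Theta(T) = \nu$.

The \emph{word} of $T$ lists its rows from the bottom one to the top one. In any word, pair the letters $q+1$ with later letters $q$ in the manner of parentheses. The \emph{raising operator} $e_q$ changes the leftmost unpaired $q+1$ into $q$, if there is one. It does not change the set of pairs. A word is \emph{highest} if no $e_q$ applies to it. Let $T \cdot Y_\mu$ denote the word of $T$ followed by the word of $Y_\mu$. This word is highest exactly when $T$ is $\mu$-dominant. Any $e_q$ that applies to it sends it to $(e_qT) \cdot Y_\mu$.

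Let $V(\lambda)$ be the irreducible $GL_n(\mathbb{C})$-module with highest weight vector $v_\lambda$. Let $\mathsf{B}$ be the group of invertible upper triangular matrices. The Demazure module $V_\pi(\lambda)$ is the span of $\mathsf{B} \pi v_\lambda$. The Kostant--Kumar module $\mathcal{K}(\mu,\pi,\lambda)$ is the $GL_n$-submodule of $V(\mu) \otimes V(\lambda)$ generated by $v_\mu \otimes V_\pi(\lambda)$.

\begin{fact}\label{facts}
(i) \cite{LS, Ka} The character of $V_\pi(\lambda)$ is $d_\lambda(\pi;x)$. The set $\D_\lambda(\pi)$ is closed under the $e_q$. It is $\{Y_\lambda\}$ for the identity and $\T_\lambda$ for the longest permutation. Suppose that $q$ precedes $q+1$ in $\pi'$ and that interchanging these two entries produces $\pi$. Then $T \in \D_\lambda(\pi)$ if and only if $e_q^{\max}T \in \D_\lambda(\pi')$. Also, $V_\pi(\lambda)$ is the span of $\mathsf{P}_q V_{\pi'}(\lambda)$, where $\mathsf{P}_q \supset \mathsf{B}$ is the $q^{th}$ minimal parabolic subgroup.

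\noindent (ii) \cite[Theorem 5.25]{Jo}, \cite[Section 2]{KRV} The multiplicity of $V(\nu)$ in $\mathcal{K}(\mu,\pi,\lambda)$ is $c_{\lambda\mu}^\nu(\pi)$.

\noindent (iii) \cite{BS} Raising operators carry each word to a unique highest word. Its content $\nu$ is the shape of the Robinson--Schensted insertion tableau of the original word. Insertion is a bijection from the words that are carried to this highest word onto $\T_\nu$.

\noindent (iv) In (iii), the original word has a weakly increasing subword of length $\nu_q$ whose letters are at least $q$.
\end{fact}

\noindent For (iv), note that row $q$ of the insertion tableau is such a subword. Knuth equivalence survives the deletion of the letters less than $q$, and it preserves the greatest length of a weakly increasing subword \cite[Chapter 3]{Fu}. We write $\nu(T,\mu)$ for the partition that (iii) assigns to $T \cdot Y_\mu$.

Fix a constant $C \geq 1$. The constants implied by $O(\cdot)$ depend only on $C$. We write $o_\epsilon(1)$ for a quantity that is bounded by a function of $C$ and $\epsilon$ which tends to $0$ with $\epsilon$. The \emph{profile} $\pr{\alpha}$ of an $n$-tuple $\alpha$ is the piecewise linear function on $[0,1]$ with $\pr{\alpha}(q/n) := n^{-2}(\alpha_1 + \cdots + \alpha_q)$. Profiles are compared in the sup norm. If $\alpha$ and $\beta$ are partitions with parts of size $O(n)$, then
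\begin{equation}\label{ellone}
\| \pr{\alpha} - \pr{\beta} \| \leq \epsilon \quad \text{implies} \quad \textstyle\sum_i |\alpha_i - \beta_i| = O(\sqrt{\epsilon}\, n^2).
\end{equation}
To see this, cut $[0,1]$ into $\lceil \epsilon^{-1/2} \rceil$ equal intervals and compare the two monotone derivatives with their means on these intervals.

A \emph{convergent sequence} specifies for each $n$ a triple $(\lambda,\mu,\pi)$ of rank $n$ with $\lambda_1, \mu_1 \leq Cn$, in such a way that $\pr{\lambda}$, $\pr{\mu}$, and $n^{-1} r_\pi(\lfloor xn \rfloor, \lfloor yn \rfloor)$ converge uniformly. We call their limits $(\bar\lambda, \bar\mu, \bar r)$ the \emph{limit data}. The third condition is the usual convergence to a permuton.

Let $\mathcal{P}$ be the compact space of $2C$-Lipschitz functions on $[0,1]$ that vanish at $0$. Let $\mathcal{B}(f,\epsilon)$ denote an open ball in it. A sequence of finite measures $a_n$ on $\mathcal{P}$ \emph{has the entropy function} $\sigma : \mathcal{P} \to [-\infty,\infty)$ if for every $f \in \mathcal{P}$
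\begin{equation}\label{entropy}
\sigma(f) = \lim_{\epsilon \to 0} \limsup_{n \to \infty} n^{-2} \log a_n(\mathcal{B}(f,\epsilon)) = \lim_{\epsilon \to 0} \liminf_{n \to \infty} n^{-2} \log a_n(\mathcal{B}(f,\epsilon)).
\end{equation}
By compactness, this implies that $n^{-2} \log \int e^{n^2 F} da_n \to \max(F + \sigma)$ for every continuous $F$. It also implies that the normalized measures satisfy a large deviation principle at speed $n^2$ with rate function $\max\sigma - \sigma$. See Theorems 4.1.11 and 4.3.1 of \cite{DZ}.

\section{Chains and Demazure tableaux}

Here we restate the right key condition in terms of the census matrix.

Let $T \in \T_\lambda$. Its \emph{support} consists of the cells with $m_{ij} > 0$ together with the diagonal cells $(i,i)$. The diagonal cells record a latent column $1, 2, \ldots, n$ that has been prepended to $T$. A \emph{chain} is a sequence of cells of the support whose rows and whose values both strictly increase. Let $L_T(p,q)$ be the greatest length of a chain whose rows are at most $p$ and whose values exceed $q$. Note that $L_T(p,q) \leq \min\{p, n-q\}$.

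\begin{prop}\label{chain}
We have $T \in \D_\lambda(\pi)$ if and only if $L_T(p,q) \leq r_\pi(p,q)$ for all $p$ and $q$.
\end{prop}

\begin{proof}
Induct on the length of $\pi$. For the identity we have $r_\pi(p,q) = (p-q)_+$. The conditions with $p = q$ force $T = Y_\lambda$, and $Y_\lambda$ satisfies all of the conditions.

Now let $\pi'$, $\pi$, and $q$ be as in Fact \ref{facts}(i). Their rank functions agree at $(p,q')$ for $q' \neq q$; write $r(p,q')$ for these numbers. Considering which of $q$ and $q+1$ occur among the first $p$ entries gives
\begin{equation}\label{ranks}
\begin{aligned}
r_\pi(p,q) &= \min\{ r(p,q-1), \; r(p,q+1) + 1 \}, \\
r_{\pi'}(p,q) &= \max\{ r(p,q-1) - 1, \; r(p,q+1) \}.
\end{aligned}
\end{equation}

Regard the latent column as part of $T$. Among the letters $q$ and $q+1$ of the word it only inserts an adjacent pair, and so it does not affect $e_q$. We claim that $e_q$ preserves $L_T(p,q')$ for $q' \neq q$. This is clear when $q' > q$. When $q' < q$, a chain has at most two cells with values in $\{q,q+1\}$. Its other cells and the bound $p$ confine these to an interval of rows. One such cell is available when those rows contain $q$ or $q+1$. Two are available when those rows contain a $q$ strictly above a $q+1$, that is, when they contain both members of some pair. Neither condition is changed by $e_q$. This proves the claim.

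Every $T$ satisfies $L_T(p,q) \leq \min\{ L_T(p,q-1), L_T(p,q+1) + 1 \}$. In $T' := e_q^{\max}T$ every $q+1$ is paired with a $q$ in a higher row. So a chain of $T'$ that starts with the value $q+1$ can be extended backward with a value $q$. Hence $L_{T'}(p,q) \leq \max\{ L_{T'}(p,q-1) - 1, L_{T'}(p,q+1) \}$. Comparing these two inequalities with \eqref{ranks} shows that $L_T \leq r_\pi$ if and only if $L_{T'} \leq r_{\pi'}$. Apply Fact \ref{facts}(i).
\end{proof}

Let $\tau$ be the transposition of $1$ and $n$.

\begin{lem}\label{plus}
For $\pi \in S_n$ there is $\pi^+ \in S_n$ such that $r_{\pi^+}(p,q) = \min\{ r_\pi(p,q) + 1, p, n-q \}$. The module $V_{\pi^+}(\lambda)$ is the span of $\mathsf{B} \tau V_\pi(\lambda)$.
\end{lem}

\begin{proof}
Successively for $q = n-1, \ldots, 1$ and then for $q = 1, \ldots, n-1$, interchange the entries $q$ and $q+1$ if $q$ comes first. Each step updates the rank function by the first formula of \eqref{ranks}. For $q \geq 1$ the first sweep produces $\min\{ r_\pi(p,q-1), n-q \}$. The second sweep then produces the stated function. The product of the corresponding subgroups $\mathsf{P}_q$ is the closure of $\mathsf{B}\tau\mathsf{B}$. Apply Fact \ref{facts}(i).
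\end{proof}

Let $\pi^{+k}$ be the result of applying this lemma $k$ times. By Proposition \ref{chain}:
\begin{equation}\label{slack}
\text{If } L_T \leq r_\pi + k, \text{ then } T \in \D_\lambda(\pi^{+k}).
\end{equation}

\section{Nearby shapes, nearby permutations}

In this section we show that small changes in $\lambda$, $\mu$, and $\pi$ are harmless, as are small failures of $\mu$-dominance. We say that a $GL_n$-module $E$ is \emph{$\epsilon$-small} if $\dim E \leq e^{\epsilon n^2}$ and each of its weights $\theta$ has $\sum |\theta_i| \leq \epsilon n^2$.

\begin{lem}\label{tensor}
Let $\lambda$ and $\hat\lambda$ be partitions with parts of size $O(n)$ whose profiles are within $\epsilon$ of each other. Let $k \leq \epsilon n$ and set $\hat\pi := \pi^{+k}$. There is an $o_\epsilon(1)$-small module $E$ and a $GL_n$-map $V(\lambda) \otimes E \to V(\hat\lambda)$ under which the image of $V_\pi(\lambda) \otimes E$ contains $V_{\hat\pi}(\hat\lambda)$.
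\end{lem}

\begin{proof}
First we pass from $\pi$ to $\pi^+$. Let $F \in \mathfrak{gl}_n$ be the matrix unit in position $(n,1)$. Let $E_1$ be the span in the enveloping algebra of the conjugates of $F^a$ for $0 \leq a \leq \lambda_1$. Since $F^a$ is a lowest weight vector, its conjugates span a copy of a summand of $\mathrm{Sym}^a(\mathbb{C}^n) \otimes \mathrm{Sym}^a(\mathbb{C}^n)^*$. So $\dim E_1 \leq 4^{n+\lambda_1}$, and its weights have $\sum|\theta_i| \leq 2\lambda_1$. The action map $V(\lambda) \otimes E_1 \to V(\lambda)$ is a $GL_n$-map. The image of $V_\pi(\lambda) \otimes E_1$ is stable under $\mathsf{B}$. It contains $\exp(F) V_\pi(\lambda)$, because $F^{\lambda_1+1}$ acts as zero. Since $\exp(F) \in \mathsf{B}\tau\mathsf{B}$, this image contains $V_{\pi^+}(\lambda)$ by Lemma \ref{plus}.

Next we pass from $\lambda$ to $\hat\lambda$. Lengthen the rows that are too short, from the top down. Then shorten the rows that are too long, from the bottom up. By Pieri's rule there is a surjection $V(\lambda) \otimes E_2 \to V(\hat\lambda)$, where $E_2$ is a tensor product of $n$ symmetric powers of $\mathbb{C}^n$ or of its dual. Their degrees add up to $d := \sum |\hat\lambda_i - \lambda_i|$, and so $\dim E_2 \leq \binom{n^2+d}{d}$. The subspace $v_\lambda \otimes E_2$ generates $V(\lambda) \otimes E_2$. Hence its image is nonzero. This image is stable under $\mathsf{B}$, and so it contains $v_{\hat\lambda}$. Applying $\hat\pi$ and then $\mathsf{B}$ shows that the image of $V_{\hat\pi}(\lambda) \otimes E_2$ contains $V_{\hat\pi}(\hat\lambda)$.

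Take $E := E_1^{\otimes k} \otimes E_2$ and use \eqref{ellone} to bound $d$.
\end{proof}

\begin{cor}\label{compare}
Continue with these hypotheses, and suppose that $\mu$ and $\hat\mu$ are related as $\lambda$ and $\hat\lambda$ are. There is $\delta = o_\epsilon(1)$ such that for every $f \in \mathcal{P}$:

\noindent (i) The number of tableaux in $\D_{\hat\lambda}(\hat\pi)$ whose content profile is within $\epsilon$ of $f$ is at most $e^{\delta n^2}$ times the number of tableaux in $\D_\lambda(\pi)$ whose content profile is within $\delta$ of $f$.

\noindent (ii) The sum of $c_{\hat\lambda\hat\mu}^{\nu}(\hat\pi)$ over $\|\pr{\nu} - f\| \leq \epsilon$ is at most $e^{\delta n^2}$ times the sum of $c_{\lambda\mu}^\nu(\pi)$ over $\|\pr{\nu} - f\| \leq \delta$.
\end{cor}

\begin{proof}
For (i), compare weight spaces in the lemma. For (ii), also apply the lemma to $\mu$ and $\hat\mu$ with the identity permutation and $k = 0$. Call the resulting module $E'$. Tensoring the two maps shows that $\mathcal{K}(\hat\mu,\hat\pi,\hat\lambda)$ is contained in a homomorphic image of $\mathcal{K}(\mu,\pi,\lambda) \otimes E \otimes E'$. Each $V(\nu) \otimes E \otimes E'$ has at most $\dim (E \otimes E')$ irreducible components. Their highest weights differ from $\nu$ by weights of $E \otimes E'$. Apply Fact \ref{facts}(ii).
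\end{proof}

\begin{lem}\label{fiber}
Let $\nu$ be a partition with parts of size $O(n)$. At most $\exp(o_\epsilon(1) n^2)$ tableaux in $\T_\nu$ have content profile within $\epsilon$ of $\pr{\nu}$.
\end{lem}

\begin{proof}
If such a tableau has content $\theta$, then $\sum_{i,j} (j-i) m_{ij} = \sum_q \sum_{j \leq q} (\nu_j - \theta_j) \leq \epsilon n^3$. So the $m_{ij}$ with $j - i > \sqrt{\epsilon}\, n$ add up to at most $\sqrt{\epsilon}\, n^2$. There are at most $\sqrt{\epsilon}\, n^2$ cells with $0 < j-i \leq \sqrt{\epsilon}\, n$, and their entries add up to $O(n^2)$. Each of these two groups of entries can be chosen in at most $\binom{O(n^2)}{\lfloor \sqrt{\epsilon}\, n^2 \rfloor}$ ways. The shape then determines the diagonal entries.
\end{proof}

\section{Potentials and good blocks}

The following proposition is the heart of the paper. Its proof occupies this section and the next two.

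\begin{prop}\label{rep}
Fix a convergent sequence, a profile $f$, and a number $s \geq 0$. For infinitely many $n$ let $\A_n$ be a nonempty subset of $\D_\lambda(\pi)$. Suppose that $\liminf n^{-2} \log|\A_n| \geq s$ and that $\max_{T \in \A_n} \| \pr{\Theta(T)} - f \| \to 0$. Let $\epsilon > 0$. Then for every sufficiently large $N$ there are partitions $\hat\lambda, \hat\mu$ of rank $N$ with parts of size $O(N)$, and a set $\hat\A \subseteq \T_{\hat\lambda}$, such that for all $\hat T \in \hat\A$:

\noindent (i) We have $\log |\hat\A| \geq (s - \epsilon) N^2$.

\noindent (ii) The profiles of $\hat\lambda$, $\hat\mu$, and $\Theta(\hat T)$ are within $\epsilon$ of $\bar\lambda$, $\bar\mu$, and $f$ respectively.

\noindent (iii) We have $L_{\hat T}(p,q) \leq N \bar r(p/N, q/N) + \epsilon N$ for all $p$ and $q$.

\noindent (iv) If every $\A_n$ consists of $\mu$-dominant tableaux, then $\pr{\nu(\hat T, \hat\mu)}$ is within $\epsilon$ of $\bar\mu + f$.
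\end{prop}

We refer to the hypothesis of (iv) as the \emph{dominant case}. Fix a large integer $t$ and set $\eta := t^{-2}$. We will obtain the conclusions with $O(1/t)$ in place of $\epsilon$. Appending $o(n)$ zeros to $\lambda$ and $\mu$ and $o(n)$ fixed points to $\pi$ changes none of the hypotheses. So we may assume that each $n$ at hand is divisible by $k_n!$, where $k_n \to \infty$ and $k_n! \leq \sqrt{n}$.

Let $T \in \A_n$. For $0 \leq h < t$ set $q_h := hn/t$. Let $G_h(i,j)$ be the greatest length of a chain whose rows are at most $i$ and whose values lie in $(q_h, j]$. The \emph{potentials} of $T$ are $X$ and $G_0, \ldots, G_{t-1}$, together with $W$ in the dominant case. Set $X(0,j) := X(1,j)$ and $W(i,0) := W(i,1)$. Then each potential maps $\{0, \ldots, n\}^2$ to $[0,2Cn]$. It is monotone in each variable, in directions that do not depend on $T$. Along a chain whose values exceed $q_h$, the potential $G_h$ strictly increases. So if such a chain runs from the cell $u$ to the cell $v$, then
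\begin{equation}\label{chainbd}
\text{its length is at most } G_h(v) - G_h(u) + 1.
\end{equation}

A \emph{path} is a sequence of distinct cells with nonzero entries whose rows weakly decrease and whose values weakly increase. Its \emph{weight} is the sum of these entries. The letters of a weakly increasing subword of the word of $T$ lie on a path. For $v = (i,j)$ set $v^- := (i-1,j)$. In the dominant case, any cell $v'$ that follows $v$ on a path has $W(v') \leq W(v^-) = W(v) - m_{ij}$. So if a path runs from $u$ to $v$, then
\begin{equation}\label{pathbd}
\text{its weight is at most } W(u) - W(v^-).
\end{equation}

Given a divisor $M$ of $n$, set $\ell := n/M$. Cut the census matrix into $\ell \times \ell$ \emph{blocks} $(a,b)$, for $a, b \in [M]$. The \emph{closure} of the block $(a,b)$ is $[(a-1)\ell, a\ell] \times [(b-1)\ell, b\ell]$.

\begin{lem}\label{flat}
There is a multiple $M$ of $t^2$ with the following property. For arbitrarily large $n$, the number $K := \eta\ell$ is an integer and there is a subset $\A \subseteq \A_n$ with $|\A| \geq e^{-\eta n^2}|\A_n|$ for which all but $\eta M^2$ blocks are flat. Here a block is \emph{flat} if for each potential $\Phi$ there is an affine function $\Phi^*$ such that $|\Phi - \Phi^*| \leq K$ on the closure of the block for every $T \in \A$. The two slopes of $\Phi^*$ must have absolute value at most $K$, and $\Phi^*$ must be monotone in the same directions as $\Phi$.
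\end{lem}

\begin{proof}
Classify the tableaux in $\A_n$ by the values of their potentials on the grid of mesh $n/k_n!$. There are $\exp(o(n^2))$ classes. Let $\A$ be a largest one. For each potential set $\phi_n(z) := n^{-1}\Phi(\lfloor nz \rfloor)$ for $z \in [0,1]^2$, using one member of $\A$. For a fixed rational point $z$ and large $n$, this number is the same for all members. Pass to a subsequence on which the $\phi_n$ converge at all rational points, and set $\phi := \limsup \phi_n$.

Each $\phi$ is monotone in each variable. By Lebesgue's theorem for such functions \cite{CC}, it is differentiable almost everywhere. Let $S_\gamma$ be the set of points $z$ at which every $\phi$ has a tangent plane, and differs from it by at most $\frac{\eta}{4}|z'-z|_\infty$ at all $z'$ with $|z'-z|_\infty \leq \gamma$. As $\gamma$ decreases to $0$, the outer measure of $S_\gamma$ increases to $1$. Fix $\gamma$ for which it exceeds $1 - \eta$, and take $M \geq 1/\gamma$. Then all but $\eta M^2$ of the rescaled blocks meet $S_\gamma$. On the closure of such a block, each $\phi$ is within $\eta/(4M)$ of a tangent plane.

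Fix a rational grid that refines the blocks and on whose squares these finitely many planes vary by less than $\eta/(4M)$. For large $n$ each $\phi_n$ is within $\eta/(4M)$ of $\phi$ on this grid. By monotonicity, a potential of any $T \in \A$ lies on each grid square between its values at two corners. So the rescaled tangent planes serve as the $\Phi^*$. Their slopes do not depend on $n$, while $K \to \infty$.
\end{proof}

Fix this $M$. Fix one such $n$, so large that $\log|\A_n| \geq (s - 1/t)n^2$ and that the profiles and the rescaled rank function are within $1/t$ of their limits. Through Section 7 the symbols $\lambda, \mu, \pi$ refer to this $n$.

A block $(a,b)$ is \emph{good} if it is flat and $a < b$. Otherwise it is \emph{bad}. A \emph{patch} for a good block is the restriction to that block of the census matrix of some $T \in \A$. For each patch we choose one such $T$, and call its potentials the potentials of the patch. Let $\mathcal{F}_{ab}$ be the set of patches for $(a,b)$. At most $2\eta n^2$ cells lie in bad blocks with $a \leq b$, and the entries of a census matrix add up to at most $Cn^2$. So the bad blocks can be filled in at most $\exp(O(\eta \log (1/\eta))\, n^2)$ ways. Hence
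\begin{equation}\label{count}
\sum_{(a,b) \text{ good}} \log |\mathcal{F}_{ab}| \; \geq \; (s - O(1/t))\, n^2.
\end{equation}

\section{Patchwork tableaux}

Here we construct $\hat\A$ and prove Parts (i) and (ii) of Proposition \ref{rep}.

Let $N \geq tn$. Let $\kappa$ be the largest integer such that $(1 + 36/t)\kappa n \leq N$. So $\kappa n = N - O(N/t)$. For an index $I$ set $\bar I := \lceil I/\kappa \rceil$, and do the same coordinatewise for cells.

Fix $T^0 \in \A$, with census matrix $m^0$ and potentials $\Phi^0$. Its \emph{inflation} is obtained by replacing each box that has value $j$ with a $\kappa \times \kappa$ square of boxes whose rows have the values $\kappa(j-1)+1, \ldots, \kappa j$. This is a semistandard tableau. Its census matrix has $\tilde m_{IJ} = \kappa\, m^0_{\bar I \bar J}$ if $I \equiv J$ mod $\kappa$, and $\tilde m_{IJ} = 0$ otherwise. Its $X$-potential is $\tilde X(I,J) = \kappa X^0(\bar I, j)$, where $j$ is $\lfloor J/\kappa \rfloor$ or $\lceil J/\kappa \rceil$.

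The block $(a,b)$ inflates to the \emph{region} $(a,b)$, which we call good or bad accordingly. Cut the $\kappa n \times \kappa n$ array into $\ell \times \ell$ \emph{tiles} $(A,B)$, for $A, B \in [\kappa M]$. The tile $(A,B)$ lies in the region $(\bar A, \bar B)$. A \emph{patchwork} is a matrix $\hat m$ that agrees with $\tilde m$ on the bad regions and that has an arbitrary patch from $\mathcal{F}_{ab}$ on each of the $\kappa^2$ tiles of each good region $(a,b)$. It is upper triangular. By \eqref{count}, there are at least $\exp((s - O(1/t))N^2)$ patchworks.

Fix a patchwork. On a good region set $\tilde\Phi^*(u) := \kappa\, \Phi^*(u/\kappa)$. This affine function has the same slopes as $\Phi^*$. If $u$ is in the closure of the region, and the cell $u'$ in the closure of the block is within $1$ of $u/\kappa$ in each coordinate, then
\begin{equation}\label{coarse}
|\tilde\Phi^*(u) - \kappa\, \Phi^0(u')| \leq 3\kappa K.
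\end{equation}
For a tile in this region, translate a potential $\Phi$ of its patch to the closure of the tile. After adding a suitable integer constant, we obtain a \emph{tile potential} $\Phi^{\rm tile}$ such that
\begin{equation}\label{fine}
|\Phi^{\rm tile} - \tilde\Phi^*| \leq 2K.
\end{equation}

A patchwork need not come from a tableau. To repair it, we first turn each column $B$ of tiles into a skew tableau. For $I \in [\kappa n]$ set $A := \lceil I/\ell \rceil$. For $(B-1)\ell \leq J \leq B\ell$, let $Z_B(I,J)$ be $X^{\rm tile}(I,J)$ if the tile $(A,B)$ is in a good region. Otherwise let it be $\tilde X(I,J)$. In both cases its increments in $J$ are the $\hat m_{IJ}$. By \eqref{coarse} and \eqref{fine} we have $|Z_B - \tilde X| \leq 5\kappa K$. Set
\[
\hat X_B(I,J) := Z_B(I,J) + 6K(B-A)_+ + 10\kappa K(\bar B - \bar A)_+ + \lfloor (\kappa n - I)/t \rfloor.
\]
Define $\alpha^B_I := \hat X_B(I,(B-1)\ell)$ and $\beta^B_I := \hat X_B(I,B\ell)$. Use the same formulas to define $\alpha^B$ for $B = \kappa M + 1$, taking $Z_B(I,\kappa n) := \tilde X(I,\kappa n)$. We say that a partition is \emph{stepped} if its $I^{th}$ part exceeds its $(I+1)^{st}$ part for every multiple $I < \kappa n$ of $t$.

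\begin{lem}\label{layers}
Let $B \in [\kappa M]$.

\noindent (i) The tuples $\alpha^B$ and $\beta^B$ are stepped partitions. Placing $\hat m_{IJ}$ values $J$ in row $I$, for $(B-1)\ell < J \leq B\ell$, produces a semistandard tableau of shape $\beta^B/\alpha^B$.

\noindent (ii) We have $0 \leq \alpha^{B+1}_I - \beta^B_I \leq w_B$, where $w_B := 26\kappa K$ if $\kappa$ divides $B$ and $w_B := 10K$ otherwise. This difference is zero when $I > B\ell$.
\end{lem}

\begin{proof}
For (ii), compare $Z_{B+1}(I,B\ell)$ with $Z_B(I,B\ell)$. They are equal unless one of the tiles $(A,B)$ and $(A,B+1)$ is in a good region. If both lie in the same good region, they differ by at most $4K$ by \eqref{fine}. Here $A < B$, and so the second term of $\hat X$ grows by $6K$. If they lie in different regions and one of these is good, they differ by at most $10\kappa K$. Here $\bar A \leq \bar B$, and so the third term grows by $10\kappa K$. This gives both bounds. When $A > B$, neither tile is in a good region and neither term grows. Since $\alpha^1_I = \lfloor (\kappa n - I)/t \rfloor$, it follows that all of the tuples are non-negative.

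For (i), let $(B-1)\ell \leq J < B\ell$. We have $Z_B(I+1,J+1) \leq Z_B(I,J)$ if rows $I$ and $I+1$ meet the same tile of this column, or if both meet bad regions. If they meet different tiles of one good region, this inequality fails by at most $6K$. This follows from \eqref{fine} and the bound on the slopes. Here $A < B$, and so the second term of $\hat X_B$ drops by $6K$. If they meet different regions and one of these is good, the inequality fails by at most $10\kappa K$. Here $\bar A < \bar B$, and so the third term drops by $10\kappa K$. Therefore $\hat X_B(I+1,J+1) \leq \hat X_B(I,J)$ in every case. The last term makes this strict when $t$ divides $I$. Since $\hat X_B$ weakly increases in $J$, both assertions follow.
\end{proof}

Set $\hat\lambda := \alpha^{\kappa M+1}$, with zeros appended to give it rank $N$. This is a stepped partition, and it does not depend on the patchwork. Set $\hat\mu_q := \kappa\mu_{\bar q}$ for $q \leq \kappa n$, and append zeros to it as well.

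Next we fill the gaps $\alpha^{B+1}/\beta^B$. For $0 \leq g \leq w_B$, the entrywise minimum of $\beta^B + (g, \ldots, g)$ and $\alpha^{B+1}$ is a stepped partition. These partitions cut the gap into $w_B$ \emph{strips}, each having at most one box in each row. For each strip, empty or not, create $t$ consecutive \emph{new values}. Insert these, in the order of the strips, just after the \emph{old value} $B\ell$. Divide the rows into consecutive \emph{groups} of $t$ rows. In a strip, give the $i^{th}$ of its new values to any box that is in the $i^{th}$ row of its group. Since the partitions are stepped, two boxes of a strip that are in the same column belong to the same group. So each strip is semistandard. There are at most $10K \cdot \kappa M + 26\kappa K \cdot M = 36\eta\kappa n$ strips, and hence at most $36\kappa n/t$ new values.

Renumber all of the old and new values as $1, 2, 3, \ldots$. These numbers are at most $N$. The old value $J$ receives a number between $J$ and $J + 36N/t$. We now have a semistandard tableau of shape $\hat\lambda/\alpha^1$. Its values in row $I$ are at least $I$, by the triangularity of $\hat m$ and by Lemma \ref{layers}(ii). So filling $\alpha^1$ with $Y_{\alpha^1}$ produces a tableau $\hat T \in \T_{\hat\lambda}$. Let $\hat\A$ be the set of these \emph{patchwork tableaux}. The shape $\alpha^1$ and the renumbering do not depend on the patchwork. So $\hat T$ determines $\hat m$, and Part (i) of Proposition \ref{rep} follows.

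Every $\hat X_B$ is within $O(N/t)$ of $\tilde X$. So in each row, the number of values of $\hat T$ up to the old value $J$ is within $O(N/t)$ of that number for the inflation of $T^0$. Inflation does not change the profile of a shape or of a content. Renumbering the values and passing from rank $\kappa n$ to rank $N$ change profiles by $O(1/t)$. This proves Part (ii).

\section{Chains and paths in a patchwork tableau}

A chain or a path is monotone in both coordinates. So it visits at most $2M$ regions, and at most $2\kappa$ tiles in each region. We will incur an error of $O(K)$ for each tile and of $O(\kappa K)$ for each region. These errors add up to $O(\kappa MK) = O(\eta N)$.

\begin{proof}[Proof of Proposition \ref{rep}(iii)]
Take a chain of $\hat T$ whose rows are at most $p$ and whose values exceed $q$. Discard its $O(N/t)$ cells whose values are not old, and return to the old numbering. A remaining cell that does not come from $\hat m$ was a diagonal cell of $\hat T$. It is now some $(I,J)$ with $J \leq I$. Replace it by $(J,J)$. Since $\hat m$ is upper triangular, the rows still strictly increase. So we have a chain in the support of $\hat m$. If it is empty there is nothing to prove. Its rows are at most $p' := \min\{p,\kappa n\}$. Its values exceed $\kappa q_h$ for some $h$ with $\kappa q_h = q + O(N/t)$. Write $G := G_h$.

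Suppose that the first and last cells of this chain in some region are $u$ and $v$. We claim that it has at most $\kappa(G^0(\bar v) - G^0(\bar u)) + 16\kappa K$ cells there.

In a bad region, every cell $(I,J)$ of the support has $I \equiv J$ mod $\kappa$. Sort the cells of the chain by this residue. The map $u \mapsto \bar u$ carries each of the $\kappa$ classes injectively to a chain of $T^0$. Apply \eqref{chainbd} to each of these chains.

In a good region all of the values exceed $\kappa q_h$, since $\ell$ divides $q_h$. So \eqref{chainbd} can be applied to each patch. If the chain runs from $u'$ to $v'$ within a tile, then by \eqref{fine} it has at most $\tilde G^*(v') - \tilde G^*(u') + 5K$ cells in that tile. The function $\tilde G^*$ weakly increases along the chain. So these bounds add up to at most $\tilde G^*(v) - \tilde G^*(u) + 10\kappa K$. Apply \eqref{coarse} to finish the proof of the claim.

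Now add over the regions, using the monotonicity of $G^0$. The length of the chain is at most
\[
\kappa\, G^0(\overline{p'}, n) + 32\kappa MK \; = \; \kappa\, L_{T^0}(\overline{p'}, q_h) + O(\eta N).
\]
By Proposition \ref{chain}, the first term is at most $\kappa\, r_\pi(\overline{p'}, q_h)$. Rank functions are $1$-Lipschitz in each variable. So by the choice of $n$ this is $N\bar r(p/N,q/N) + O(N/t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rep}(iv)]
Set $\nu^0 := \mu + \Theta(T^0)$. This is a partition, and $W^0(i,j) \leq \nu^0_j$. First we bound the weight of a path in $\hat m$. Suppose that its first and last cells in some region are $u$ and $v$. We claim that its weight there is at most $\kappa(W^0(\bar u) - W^0(\bar v^-)) + 16\kappa K$.

In a bad region, the nonzero entries that lie over one cell of $m^0$ form a chain. So a path uses at most one of them. Hence $u \mapsto \bar u$ carries this part of the path injectively to a path of $T^0$, dividing its weight by $\kappa$. Apply \eqref{pathbd}.

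In a good region, suppose that the path runs from $u'$ to $v'$ within a tile. By \eqref{pathbd}, \eqref{fine}, and the bound on the slopes, its weight in that tile is at most $\tilde W^*(u') - \tilde W^*(v') + 5K$. The function $\tilde W^*$ weakly decreases along the path. So we can add these bounds and apply \eqref{coarse}. Since $W^0(\bar v) \geq W^0(\bar v^-)$, the claim follows.

If the path leaves one region at $v$ and enters the next at $u$, then $W^0(\bar u) \leq W^0(\bar v^-)$ by the dominance of $T^0$. Also $W^0(i,j) \geq \mu_j$. So adding over the regions shows that a path whose first and last old values are $J$ and $J'$ has weight at most
\begin{equation}\label{total}
\kappa\, \nu^0_{\bar J} - \kappa\, \mu_{\overline{J'}} + O(\eta N).
\end{equation}

Now take a weakly increasing subword of $\hat T \cdot Y_{\hat\mu}$ whose letters are at least $q$. Its letters that do not come from $\hat m$ have three sources. Those from $Y_{\alpha^1}$ lie in a single row, and so there are at most $N/t$ of them. Each of its letters from the strips lies either in a later strip or in a higher group of rows than the preceding such letter. So there are at most $36\eta N + N/t$ of these. Those from $Y_{\hat\mu}$ lie in a single row. So there are at most $\hat\mu_q$ of them, and at most $\hat\mu_{J'} = \kappa\mu_{\overline{J'}}$ of them if the subword has letters from $\hat m$. In that case $J \geq q - D$, where $D := \lfloor 36N/t \rfloor$.

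Set $\tilde\nu_J := \kappa\nu^0_{\bar J}$ for $J \leq \kappa n$, and append zeros to give it rank $N$. By \eqref{total} and Fact \ref{facts}(iv), the $q^{th}$ part of $\nu(\hat T,\hat\mu)$ is at most $\tilde\nu_{\max\{1,q-D\}} + O(N/t)$. Taking partial sums gives $\pr{\nu(\hat T,\hat\mu)} \leq \bar\mu + f + O(1/t)$. Raising operators do not decrease the partial sums of the content. So by Part (ii) we also have $\pr{\nu(\hat T,\hat\mu)} \geq \pr{\hat\mu + \Theta(\hat T)} \geq \bar\mu + f - O(1/t)$.
\end{proof}

\section{Existence of the large rank limits}

We can now prove our two main results. Fix a convergent sequence with limit data $(\bar\lambda,\bar\mu,\bar r)$. Let $\delta_f$ denote the unit mass at $f \in \mathcal{P}$.

\begin{thm}\label{thmD}
(i) The measures $a_n := \sum_{T \in \D_\lambda(\pi)} \delta_{\pr{\Theta(T)}}$ have an entropy function $\sigma$. It depends only on $\bar\lambda$ and $\bar r$. So the content profile of a uniformly random Demazure tableau satisfies a large deviation principle at speed $n^2$.

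\noindent (ii) For every continuous $y : [0,1] \to \mathbb{R}$,
\[
\lim_{n \to \infty} n^{-2} \log d_\lambda\bigl(\pi; e^{y(1/n)}, \ldots, e^{y(1)}\bigr) = \max_{f \in \mathcal{P}} \Bigl( \sigma(f) + \int_0^1 y f' \Bigr).
\]
In particular, $n^{-2} \log \dim V_\pi(\lambda)$ converges.
\end{thm}

\begin{proof}
Fix $f \in \mathcal{P}$. Let $s$ be the first double limit in \eqref{entropy}. We show that the second double limit is at least $s$, even if it is computed from another convergent sequence with the same limit data. This will prove (i). There are only $\exp(O(n^2))$ census matrices, and so $s < \infty$. We may assume $s \neq -\infty$, in which case $s \geq 0$. Choose $\epsilon_n \to 0$ and a subsequence along which $n^{-2}\log a_n(\mathcal{B}(f,\epsilon_n)) \to s$. Let $\A_n$ be the set of tableaux counted here.

Let $\epsilon > 0$ and let $N$ be large. Apply Proposition \ref{rep}. Now let $(\lambda,\mu,\pi)$ denote the triple of rank $N$ from the other sequence. Set $\hat\pi := \pi^{+k}$ with $k := \lceil 2\epsilon N \rceil$. By Proposition \ref{rep}(iii) and \eqref{slack}, we have $\hat\A \subseteq \D_{\hat\lambda}(\hat\pi)$. Apply Corollary \ref{compare}(i) with $3\epsilon$ in place of $\epsilon$. It shows that at least $\exp((s - o_\epsilon(1))N^2)$ tableaux in $\D_\lambda(\pi)$ have content profile within $o_\epsilon(1)$ of $f$. This holds for all large $N$. Let $\epsilon \to 0$.

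For (ii), note that $\sum_i \theta_i\, y(i/n) = n^2 \int_0^1 y \pr{\theta}' + o(n^2)$ uniformly over the contents $\theta$. The functional $f \mapsto \int_0^1 yf'$ is continuous on $\mathcal{P}$. Apply the remark after \eqref{entropy}.
\end{proof}

\begin{thm}\label{thmC}
The measures $b_n := \sum_\nu c_{\lambda\mu}^\nu(\pi)\, \delta_{\pr{\nu}}$ have an entropy function. It depends only on $\bar\lambda$, $\bar\mu$, and $\bar r$. In particular, this holds for the Littlewood--Richardson coefficients $c_{\lambda\mu}^\nu$.
\end{thm}

\noindent There are only $\exp(O(n))$ partitions $\nu$ here. So the entropy function also gives the growth rate of the largest single coefficient near a given profile.

\begin{proof}
Fix $g \in \mathcal{P}$ and proceed as in the preceding proof, with $f := g - \bar\mu$. This time $\A_n$ is the set of $\mu$-dominant tableaux counted by $b_n(\mathcal{B}(g,\epsilon_n))$. We again obtain $\hat\A \subseteq \D_{\hat\lambda}(\hat\pi)$, and now Proposition \ref{rep}(iv) applies.

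Let $\hat T \in \hat\A$. Raising operators carry $\hat T \cdot Y_{\hat\mu}$ to a highest word $T' \cdot Y_{\hat\mu}$. Here $T'$ is $\hat\mu$-dominant, and $T' \in \D_{\hat\lambda}(\hat\pi)$ by Fact \ref{facts}(i). The profile of $\nu := \hat\mu + \Theta(T') = \nu(\hat T,\hat\mu)$ is within $\epsilon$ of $g$. The content profile of $\hat T \cdot Y_{\hat\mu}$ is within $3\epsilon$ of $\pr{\nu}$. So by Fact \ref{facts}(iii) and Lemma \ref{fiber}, at most $\exp(o_\epsilon(1)N^2)$ members of $\hat\A$ lead to the same $T'$. Hence
\[
\sum_{\|\pr{\nu} - g\| \leq \epsilon} c_{\hat\lambda\hat\mu}^{\nu}(\hat\pi) \; \geq \; \exp\bigl((s - o_\epsilon(1))N^2\bigr).
\]
Apply Corollary \ref{compare}(ii) to return to $(\lambda,\mu,\pi)$, and let $\epsilon \to 0$.
\end{proof}

\section{Tensor products and sums of Hermitian matrices}

In this section $\pi$ is the longest permutation. The \emph{random component} of $V(\lambda) \otimes V(\mu)$ is the random partition that takes the value $\nu$ with probability
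\[
P_{\lambda\mu}(\nu) := \frac{c_{\lambda\mu}^\nu \dim V(\nu)}{\dim V(\lambda) \dim V(\mu)}.
\]

\begin{cor}\label{component}
Along a convergent sequence, the profile of the random component of $V(\lambda) \otimes V(\mu)$ satisfies a large deviation principle at speed $n^2$. The rate function depends only on $\bar\lambda$ and $\bar\mu$.
\end{cor}

\begin{proof}
Suppose that the profiles of some partitions $\nu$ with $\nu_1 \leq 2Cn$ converge to $g$. Then their derivatives converge almost everywhere, by concavity. Weyl's dimension formula and dominated convergence give
\[
n^{-2}\log\dim V(\nu) \to \Delta(g) := \iint_{0<x<y<1} \log\Bigl( 1 + \frac{g'(x) - g'(y)}{y-x} \Bigr)\, dx\, dy.
\]
Let $\sigma$ be the entropy function from Theorem \ref{thmC}. It follows that the laws of $\pr{\nu}$ have the entropy function $\sigma(g) + \Delta(g) - \Delta(\bar\lambda) - \Delta(\bar\mu)$ for concave $g$, and $-\infty$ for other $g$.
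\end{proof}

\begin{cor}\label{horn}
Let $H_n$ and $H'_n$ be $n \times n$ Hermitian matrices with uniformly bounded norms. Suppose that their empirical spectral distributions converge weakly. Let $U$ be a Haar distributed unitary matrix. Then the empirical spectral distribution of $H_n + UH'_nU^*$ satisfies a large deviation principle at speed $n^2$. The rate function depends only on the two limiting distributions.
\end{cor}

\begin{proof}
For a real $n$-tuple $\alpha$ set $O_\alpha := U \mathrm{diag}(\alpha) U^*$. In a sum of such matrices we take the unitary matrices to be independent. Set $\rho := (n-1, \ldots, 1, 0)$. Harish-Chandra's formula \cite{HC} says that
\[
\mathbb{E} \exp \mathrm{tr}\bigl(\mathrm{diag}(x)\, O_{\lambda+\rho}\bigr) = \frac{s_\lambda(e^{x_1}, \ldots, e^{x_n})}{\dim V(\lambda)} \prod_{i<j} \frac{e^{x_i} - e^{x_j}}{x_i - x_j}.
\]
Multiply the formulas for $\lambda$ and for $\mu$, and expand $s_\lambda s_\mu$. This shows that $O_{\lambda+\rho} + O_{\mu+\rho}$ has the same law as $O_{\nu+\rho} + O_\rho$, where $\nu$ is chosen independently according to $P_{\lambda\mu}$.

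After shifting and scaling, we may assume that the decreasing lists $\alpha$ and $\alpha'$ of the eigenvalues of $H_n$ and $H'_n$ have entries in $[0,1]$. Let $\gamma$ be the decreasing list of the eigenvalues of $O_\alpha + O_{\alpha'}$. For $C \geq 1$, set $\lambda_i := \lfloor Cn\alpha_i \rfloor$ and $\mu_i := \lfloor Cn\alpha'_i \rfloor$. These partitions form a convergent sequence. Using the same unitary matrices, $Cn(O_\alpha + O_{\alpha'})$ is within $2n$ of $O_{\lambda+\rho} + O_{\mu+\rho}$ in the operator norm. The $i^{th}$ eigenvalue of $O_{\nu+\rho} + O_\rho$ is within $2n$ of $\nu_i$. So $\gamma$ can be coupled with the random component $\nu$ in such a way that we always have
\[
\| \pr{n\gamma} - C^{-1}\pr{\nu} \| \leq 4/C.
\]

Fix a profile $g$ and $\epsilon > 0$. Apply the upper bound for closed sets and the lower bound for open sets from Corollary \ref{component}. This gives
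\[
\limsup n^{-2}\log \mathbb{P}\bigl( \|\pr{n\gamma} - g\| < \epsilon \bigr) \; \leq \; \liminf n^{-2}\log \mathbb{P}\bigl( \|\pr{n\gamma} - g\| < 2\epsilon + 8/C \bigr).
\]
The two sides may be computed from different sequences of matrices with the same limits. Take $C := 1/\epsilon$ and let $\epsilon \to 0$. We conclude that the laws of the $2$-Lipschitz functions $\pr{n\gamma}$ have an entropy function. The map that sends a concave profile to the distribution of its derivative is continuous. It sends $\pr{n\gamma}$ to the empirical spectral distribution. Apply the contraction principle \cite[Theorem 4.2.1]{DZ}.
\end{proof}

\section{Connecting to earlier work}

The set $\D_\lambda(\pi)$ is contained in the principal ideal $[Y_\lambda(\pi)]$ of the tableaux that are entrywise at most the key. By \cite{PW}, the two sets coincide exactly in the convex case. One might hope that they always have the same growth rate, which would reduce Theorem \ref{thmD} to a count of the lattice points in a convex set. They do not. Take $n = 3k$, the shape $\lambda = ((2ak)^k, (ak)^k, 0^k)$ for an integer $a \geq 1$, and $\pi = (2k+1, \ldots, 3k, 1, \ldots, 2k)$. The module $V_\pi(\lambda)$ is spanned by the monomials of degree at most $3ak^2$ in $2k^2$ commuting root vectors, applied to $\pi v_\lambda$. So $|\D_\lambda(\pi)| \leq (7a)^{2k^2}$. A tableau in $[Y_\lambda(\pi)]$ amounts to two arbitrary tableaux of shape $((ak)^k)$, one using $2k$ values and one using $3k$ values. So MacMahon's formula gives $|[Y_\lambda(\pi)]| \geq (a/3)^{3k^2}$. For large $a$ the growth rates differ.

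Proposition \ref{chain} should be viewed as a form of a known description. Kiritchenko, Smirnov, and Timorin \cite{KST} expressed Demazure characters as sums over unions of Kogan faces of the Gelfand--Tsetlin polytope. Knutson and Miller \cite{KM} described the corresponding unions of coordinate subspaces with forbidden chains. We included a proof because we need the statement for the tableau sets themselves. The coefficients $c_{\lambda\mu}^\nu(\pi)$ are the subject of the paper \cite{KRV} by Kushwaha, Raghavan, and Viswanath.

For the longest permutation, $d_\lambda(\pi;x)$ is a Schur function. In that case Theorem \ref{thmD}(ii) follows from the work of Guionnet and Zeitouni \cite{GZ} on spherical integrals, which also provides a formula for the limit. Belinschi, Guionnet, and Huang \cite{BGH} used those integrals to prove a large deviation principle for Kostka numbers. For Littlewood--Richardson coefficients and for $H + UH'U^*$ they proved upper bounds, with matching lower bounds at a restricted class of profiles. Narayanan and Sheffield \cite{NS} proved a large deviation principle for real hives, and hence for $H + UH'U^*$. They assume that the limiting profiles of the two spectra are strongly concave, which excludes atoms. They also express their rate in terms of a surface tension. Corollary \ref{horn} removes their hypothesis but gives no such expression. The relation between tensor products and sums of orbits that is used in its proof is classical. We know of no earlier proof of Theorem \ref{thmD} for general $\pi$, or of Theorem \ref{thmC} even for the ordinary coefficients.

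Cutting a height function into nearly affine blocks is the method that Cohn, Kenyon, and Propp \cite{CKP} used for domino tilings. Basu, Ganguly, and Sly \cite{BGS} proved the existence of a rate at speed $n^2$ in first passage percolation by paving a large box with copies of pieces of a smaller one. Sections 5--7 follow that strategy. The inflation of a tableau is the counterpart of the inflation of a permutation that Morales, Pak, and Panova \cite{MPP} considered for the growth of Schubert polynomials. What is particular to the present setting is the choice of potentials, the repair with strips, and the use of Lemma \ref{tensor} to return to exact conditions.

\begin{prob}
For the ordinary Littlewood--Richardson coefficients, is the entropy function of Theorem \ref{thmC} equal to the upper bound of \cite{BGH} at every profile? Is it concave as a function of the three profiles together?
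\end{prob}

\begin{prob}
Does a uniformly random tableau in $\D_\lambda(\pi)$ have a deterministic limit shape along every convergent sequence?
\end{prob}

\begin{thebibliography}{MMM}
\small

\bibitem[BGS]{BGS} R. Basu, S. Ganguly, A. Sly, Upper tail large deviations in first passage percolation, Comm. Pure Appl. Math. 74 (2021), 1577--1640.

\bibitem[BGH]{BGH} S. Belinschi, A. Guionnet, J. Huang, Large deviation principles via spherical integrals, Probab. Math. Phys. 3 (2022), 543--625.

\bibitem[BS]{BS} D. Bump, A. Schilling, Crystal Bases: Representations and Combinatorics, World Scientific, 2017.

\bibitem[CC]{CC} Y. Chabrillac, J.-P. Crouzeix, Continuity and differentiability properties of monotone real functions of several real variables, Math. Programming Stud. 30 (1987), 1--16.

\bibitem[CKP]{CKP} H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, J. Amer. Math. Soc. 14 (2001), 297--346.

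\bibitem[DZ]{DZ} A. Dembo, O. Zeitouni, Large Deviations Techniques and Applications, 2nd ed., Springer, 1998.

\bibitem[Fu]{Fu} W. Fulton, Young Tableaux, Cambridge University Press, 1997.

\bibitem[GZ]{GZ} A. Guionnet, O. Zeitouni, Large deviations asymptotics for spherical integrals, J. Funct. Anal. 188 (2002), 461--515.

\bibitem[HC]{HC} Harish-Chandra, Differential operators on a semisimple Lie algebra, Amer. J. Math. 79 (1957), 87--120.

\bibitem[Jo]{Jo} A. Joseph, Modules with a Demazure flag, in Studies in Lie Theory, Progr. Math. 243, Birkh\"auser, 2006, 131--169.

\bibitem[Ka]{Ka} M. Kashiwara, The crystal base and Littelmann's refined Demazure character formula, Duke Math. J. 71 (1993), 839--858.

\bibitem[KST]{KST} V. Kiritchenko, E. Smirnov, V. Timorin, Schubert calculus and Gelfand--Zetlin polytopes, Russian Math. Surveys 67 (2012), 685--719.

\bibitem[KM]{KM} A. Knutson, E. Miller, Gr\"obner geometry of Schubert polynomials, Ann. of Math. 161 (2005), 1245--1318.

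\bibitem[KRV]{KRV} M. S. Kushwaha, K. N. Raghavan, S. Viswanath, The saturation property for refined Littlewood--Richardson coefficients, arXiv:2204.03399.

\bibitem[LS]{LS} A. Lascoux, M.-P. Sch\"utzenberger, Keys and standard bases, in Invariant Theory and Tableaux, IMA Vol. Math. Appl. 19, Springer, 1990, 125--144.

\bibitem[MPP]{MPP} A. H. Morales, I. Pak, G. Panova, Asymptotics of principal evaluations of Schubert polynomials for layered permutations, arXiv:1805.04341.

\bibitem[NS]{NS} H. Narayanan, S. Sheffield, Large deviations for random hives and the spectrum of the sum of two random matrices, Ann. Probab. 52 (2024), 1093--1152.

\bibitem[PS]{PS} A. Postnikov, R. P. Stanley, Chains in the Bruhat order, J. Algebraic Combin. 29 (2009), 133--174.

\bibitem[PW]{PW} R. A. Proctor, M. J. Willis, Parabolic Catalan numbers count flagged Schur functions; Convexity of tableau sets for Demazure characters, arXiv:1612.06323.

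\bibitem[RS]{RS} V. Reiner, M. Shimozono, Key polynomials and a flagged Littlewood--Richardson rule, J. Combin. Theory Ser. A 70 (1995), 107--143.

\end{thebibliography}

\end{document}
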